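\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,enumerate}
\newtheorem{thm}{Theorem}
\newtheorem{propo}{Proposition}[section]
\newtheorem{lem}[propo]{Lemma}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbf{E}}
\renewcommand{\Pr}{\mathbf{P}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fJ}{\mathfrak{J}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\e}{\epsilon}

\begin{document}
\title{Asymptotic Waring problems for integer matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Hardy--Littlewood asymptotic formula for the number of representations of an $n\times n$ integer matrix as a sum of $s$ $k$th powers, with $s$ independent of $n$. Any $s>7k^26^{k-1}$ will do. General theorems on systems of forms apply to this problem only when $s$ grows with $n$.

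The same bound holds for sums of values of arbitrary homogeneous non-commutative polynomials of degree $k$. The main step is an analogue of Hua's lemma, of essentially optimal strength, for a moment whose order does not depend on $n$. As applications we show that, for $n\ge2$, every non-zero integer matrix $N$ is a sum of $s$ $k$th powers of matrices with entries $O(|N|^{1/k})$, and we count the representations of a matrix of trace zero as a sum of $169$ or more commutators.
\end{abstract}

\subjclass{Primary 11P05; Secondary 11P55, 11C20, 11D72, 15B36}
\maketitle
\tableofcontents

\section{Introduction}

When Waring's problem is posed in a family of rings, a basic question is whether the number of summands can be bounded in terms of the exponent alone. For rings of integers of number fields, the asymptotic formula of Siegel \cite{Si} required a number of $k$th powers which grows with the degree of the field. This dependence was removed by Birch \cite{B1}.

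For the matrix rings $M_n(\Z)$, the \emph{existence} of representations is well understood. By work of Newman \cite{N}, Richman \cite{Ri} and Vaserstein \cite{Vas}, every integer matrix of size $n\ge2$ is a sum of a number of $k$th powers that is bounded in terms of $k$. There is also a uniform geometric theory. Glazer and Hendel \cite{GH} showed that sums of boundedly many copies of a Lie algebra or matrix word map are flat, with fibers having rational singularities, and they deduced $p$-adic consequences.

The \emph{asymptotic} Waring problem asks for the number of integer solutions of
\begin{equation}\label{waring}
X_1^k+\cdots+X_s^k=N,\qquad |X_1|,\ldots,|X_s|\le P,
\end{equation}
where $|\cdot|$ is the largest absolute value of an entry. To our knowledge, no asymptotic formula with $s$ independent of $n$ has been obtained, even for $k=2$.

The difficulty is that \eqref{waring} is a system of $n^2$ equations, each of which is quite degenerate. An entry of $X^k$ lies in the ideal generated by one row of $X$, so an entry of the left hand side of \eqref{waring} has a singular locus of codimension at most $2sn$. Birch's theorem on systems of forms \cite{B2} therefore requires $s\gg n^3$, and the theorem of Rydin Myerson \cite{RM} for $k=2$ requires $s\gg n$. Arala, Getz, Hou, Hsu, Li and Wang \cite{A} developed a non-abelian circle method which goes beyond these general results for sums of squares of quaternions. For the different equation $X^{\mathsf T}AX=N$, where $A$ is positive definite, Siegel modular forms give asymptotic formulae when the size of $A$ is linear in $n$ \cite{Ra}.

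In this paper we remove the dependence on $n$ for every $k$. Set
\[
s(k)=7k^2\,6^{k-1}.
\]
The singular series $\fS$ and the singular integral $\fJ$ in the following statement are the usual ones; their definitions are recalled below.

\begin{thm}\label{main}
Let $k\ge2$, $s>s(k)$ and $n\ge1$. There is $\delta>0$ such that, uniformly in $N\in M_n(\Z)$, the number of solutions of \eqref{waring} in $M_n(\Z)$ is
\[
\fS(N)\,\fJ(N/P^k)\,P^{(s-k)n^2}+O\bigl(P^{(s-k)n^2-\delta}\bigr).
\]
If $n\ge2$, there is $c>0$ such that $\fS(N)\ge c$ for all $N$, and $\fJ(Y)\ge c$ for all $|Y|\le c$.
\end{thm}

Thus for $n\ge2$ there are no local obstructions. Every $N\ne0$ is a sum of $s$ $k$th powers of integer matrices with entries $O(|N|^{1/k})$, and this order of magnitude is best possible. Comparing the number of tuples with the number of matrices $N$ shows that such a statement forces $s\ge k$, so $s$ must depend on $k$. The exponent $\delta$, the constant $c$ and the implied constants are allowed to depend on $n$, $k$ and $s$.

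The asymptotic formula is not special to powers. Let $f\in\Z\langle x_1,\ldots,x_d\rangle$ be a homogeneous non-commutative polynomial, and let $V_n(f)$ be the $\Q$-span of its values on $M_n(\Z)^d$. We will see that if $f\ne0$ and $n>\deg f\ge2$, then $V_n(f)$ is either $M_n(\Q)$ or $\fsl_n(\Q)$.

Suppose that $f_1,\ldots,f_s$ are homogeneous of degree $k$, that $f_i$ has $d_i$ variables, and that all the $V_n(f_i)$ equal the same space $V\ne0$. Put
\[
L=V\cap M_n(\Z),\qquad R=\dim V,\qquad D=(d_1+\cdots+d_s)n^2,
\]
and let $F=f_1(\bX_1)+\cdots+f_s(\bX_s)$, where the $\bX_i$ are disjoint tuples of matrix variables. We regard $F$ as a polynomial map $\Z^D\to L$. A solution of $F=N$ over $\R$ or $\Z_p$ is \emph{non-singular} if the differential of $F$ at that point has rank $R$. Define
\[
\sigma_p(N)=\lim_{a\to\infty}
\frac{\#\{\bX\bmod p^a: F(\bX)\equiv N\bmod p^a\}}{p^{a(D-R)}},
\qquad \fS(N)=\prod_p\sigma_p(N).
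\]
Let $\fJ$ be the density of the image under $F$ of Lebesgue measure on $[-1,1]^D$, where the measure on $V\otimes\R$ gives $L$ covolume $1$.

\begin{thm}\label{general}
In this situation, let $k\ge2$ and $s>s(k)$. Then the following statements hold.
\begin{enumerate}[\rm(i)]
\item The limits $\sigma_p(N)$ exist, their product converges absolutely, and the density $\fJ$ exists and is continuous.
\item There is $\delta>0$ such that, uniformly in $N\in L$,
\[
\#\{\bX\in\Z^D:|\bX|\le P,\ F(\bX)=N\}
=\bigl(\fS(N)\fJ(N/P^k)+O(P^{-\delta})\bigr)P^{D-kR}.
\]
\item If $F=N$ has a non-singular solution over every $\Z_p$, then $\fS(N)>0$. If $F=Y$ has a non-singular solution in $(-1,1)^D$, then $\fJ(Y)>0$.
\end{enumerate}
\end{thm}

For example, we may take each $f_i$ to be a commutator. The equation $AB-BA=0$ was studied by Browning, Sawin and Wang \cite{BSW}. For sums of commutators we obtain the following.

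\begin{thm}\label{comm}
Let $s\ge169$ and $n\ge2$. There is $c>0$ such that, if $P$ is large and $N\in M_n(\Z)$ has trace zero and $|N|\le cP^2$, then the number of integer solutions of
\[
\sum_{i=1}^s(A_iB_i-B_iA_i)=N,\qquad |A_i|,|B_i|\le P,
\]
is asymptotic to $\fS(N)\fJ(N/P^2)P^{2sn^2-2(n^2-1)}$, and $\fS(N)\fJ(N/P^2)\ge c$.
\end{thm}

All these results rest on a matrix analogue of Hua's lemma. Identify $L$ with $\Z^R$, write $e(t)=e^{2\pi it}$, and for $\theta\in(\R/\Z)^R$ set
\[
S_f(\theta)=\sum_{\bX\in M_n(\Z)^d,\ |\bX|\le P}e(\theta\cdot f(\bX)).
\]

\begin{thm}\label{hua}
Let $f\in\Z\langle x_1,\ldots,x_d\rangle$ be homogeneous of degree $k\ge2$, and suppose that $R=\dim V_n(f)>0$. Then, for every $\e>0$,
\[
\int_{(\R/\Z)^R}\bigl|P^{-dn^2}S_f(\theta)\bigr|^{s(k)}\,d\theta\ll P^{-kR+\e}.
\]
\end{thm}

The exponent $-kR$ is optimal, as one sees from a neighborhood of $\theta=0$. To prove Theorem~\ref{hua} we apply Weyl differencing along sublattices on which the polarization of $f$ becomes an ordinary product of $k$ matrices of size about $n/k$. A sum of boundedly many random products of this kind is spread out as evenly as its size permits, and $O(k^2)$ choices of sublattices account for every direction in $V_n(f)$. The argument uses rational nilpotent matrices, so it does not cover orders in division algebras. We have not tried to optimize $s(k)$.

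Section 2 counts the solutions of a bilinear matrix equation by the geometry of numbers, and Section 3 deduces the estimate for random products. Theorem~\ref{hua} is proved in Section 4 and Theorem~\ref{general} in Section 5. In Section 6 we treat the local conditions and complete the proofs of Theorems~\ref{main} and~\ref{comm}.

Throughout, $P$ is a large integer and $\|t\|$ is the distance from $t$ to $\Z$. Implied constants may depend on $\e$, on all dimensions, and on the fixed polynomials and linear maps under discussion. They never depend on $P$, $\theta$ or $N$.

\section{Lattice methods}

We use the following standard facts; see \cite[Chapter VIII]{C} and \cite{Sch}. Here $\Lambda$ is a lattice of rank $r$ in a Euclidean space, with successive minima $\lambda_1\le\cdots\le\lambda_r$. The zero lattice has determinant $1$.

\begin{enumerate}[\rm(L1)]
\item $\lambda_1\cdots\lambda_r\asymp\det\Lambda$, and the number of vectors in $\Lambda$ of length at most $T$ is $\asymp\prod_i\max(1,T/\lambda_i)$.
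\item The successive minima of the dual lattice are $\asymp\lambda_r^{-1},\ldots,\lambda_1^{-1}$.
\item If $\Lambda\subseteq\Z^h$ is primitive, then the orthogonal projection of $\Z^h$ to $(\R\Lambda)^\perp$ has determinant $1/\det\Lambda$ and is dual to $\Z^h\cap(\R\Lambda)^\perp$.
\item For $\Delta\ge1$, the number of primitive sublattices of $\Z^h$ of determinant at most $\Delta$ is $O(\Delta^h)$.
\end{enumerate}

The next proof sorts matrices according to a lattice containing their rows, as in Katznelson's count of matrices of given rank \cite{K}. We enlarge the row lattice in order to account for kernels with unusually many short vectors.

\begin{propo}\label{bilinear}
Let $m\ge1$ and $1\le A\le B\le A^2$. The number of pairs of integer matrices $M$, $M'$, of sizes $m\times3m$ and $3m\times m$, such that
\[
|M|\le A,\qquad |M'|\le B,\qquad MM'=0
\]
is $O\bigl((AB)^{2m^2}\bigr)$.
\end{propo}

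\begin{proof}
Fix $M$, of rank $r\le m$, and let $\Lambda$ be the intersection of its real row space with $\Z^{3m}$. Then $\det\Lambda\ll A^r$. Let $\pi$ be the orthogonal projection to $(\R\Lambda)^\perp$, and let $\mu_1\le\cdots\le\mu_{3m-r}$ be the successive minima of $\pi(\Z^{3m})$. Suppose that exactly $j$ of them are at most $1/B$.

Choose $u_1,\ldots,u_j\in\Z^{3m}$ whose projections are linearly independent and have lengths $\mu_1,\ldots,\mu_j$. Subtracting integer combinations of the rows of $M$, we may assume that $|u_i|\ll A$. Let $\Gamma$ be the primitive lattice of rank $r+j$ containing $\Lambda$ and the $u_i$. Then
\begin{equation}\label{gamma}
\det\Gamma\le\mu_1\cdots\mu_j\det\Lambda\ll A^rB^{-j},
\end{equation}
and all the successive minima of $\Gamma$ are $O(A)$.

By (L1)--(L3), the number of $y\in\Z^{3m}$ with $My=0$ and $|y|\le B$ is
\[
\ll\prod_{i>j}B\mu_i
\asymp\frac{B^{3m-r-j}}{\mu_1\cdots\mu_j\det\Lambda}
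\le\frac{B^{3m-r-j}}{\det\Gamma}.
\]
This bounds the number of choices for each column of $M'$. On the other hand, the rows of $M$ lie in $\Gamma$. By (L1), a given $\Gamma$ therefore arises from $O\bigl((A^{r+j}/\det\Gamma)^m\bigr)$ matrices $M$.

By (L4) and a dyadic decomposition, the sum of $(\det\Gamma)^{-2m}$ over the primitive lattices satisfying $\det\Gamma\ll A^rB^{-j}$ is $O\bigl((A^rB^{-j})^m\bigr)$. In view of \eqref{gamma}, the pairs with given $r$ and $j$ number
\[
\ll\bigl(A^{2r+j}B^{3m-r-2j}\bigr)^m
=(AB)^{2m^2}\Bigl(\frac B{A^2}\Bigr)^{m(m-r)}\Bigl(\frac A{B^2}\Bigr)^{mj}
\le(AB)^{2m^2}.
\]
Summing over $r$ and $j$ completes the proof.
\end{proof}

\section{Random products}

Let $Q$ be a positive integer, and let $\xi$ be the difference of two independent uniform elements of $\{1,\ldots,Q\}$. Its characteristic function $\varphi(t)=\E\,e(t\xi)$ takes values in $[0,1]$. Moreover,
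\begin{equation}\label{fejer}
\Pr[\xi=h]\ge\frac1{2Q}\ \text{ for }|h|\le\frac Q2,
\qquad
\varphi(t)\ge\frac12\ \text{ for }\|t\|\le\frac1{10Q}.
\end{equation}

Fix $m\ge1$. Let $\Pi_k$ be a product of $k$ independent $m\times m$ matrices whose entries are independent copies of $\xi$. Put $t_k=3^{k-1}$, and let $W_k$ be a sum of $t_k$ independent copies of $\Pi_k$. Clearly $|W_k|\ll Q^k$, so the following bound is best possible.

\begin{propo}\label{products}
For every $k\ge1$ we have $\Pr[W_k=Z]\ll Q^{-km^2}$, uniformly in $Z\in M_m(\Z)$ and $Q$.
\end{propo}

\begin{proof}
For $\Theta\in M_m(\R/\Z)$ let $\chi_k(\Theta)=\E\,e(\tr(\Theta\Pi_k))$. Averaging first over the last factor of $\Pi_k$ gives a product of values of $\varphi$, so $\chi_k\ge0$. By Fourier inversion,
\[
\Pr[W_k=Z]\le\int\chi_k(\Theta)^{t_k}\,d\Theta.
\]
For $k=1$ the integral is $\Pr[\Pi_1=0]=Q^{-m^2}$.

For $k\ge2$ we use induction. Put $a=\lfloor k/2\rfloor$ and $b=k-a$, so that $a\le b\le2a$ and $t_k=3t_at_b$. All the random matrices below are independent. Since $\chi_k(\Theta)=\E\,\chi_b(\Theta\Pi_a)$, Jensen's inequality gives
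\[
\chi_k(\Theta)^{t_b}\le\E\bigl[\chi_b(\Theta\Pi_a)^{t_b}\bigr]
=\E\,e(\tr(\Theta\Pi_aW_b))=\E\,\chi_a(W_b\Theta).
\]
A second application gives
\[
\chi_k(\Theta)^{t_at_b}\le\E\bigl[\chi_a(W_b\Theta)^{t_a}\bigr]=\E\,e(\tr(\Theta W_aW_b)).
\]
Cubing and integrating, we obtain
\[
\int\chi_k(\Theta)^{t_k}\,d\Theta\le\Pr[W_aW_b+W_a'W_b'+W_a''W_b''=0],
\]
where primes denote independent copies.

This last equation has the form $MM'=0$ of Proposition~\ref{bilinear}, with $A=CQ^a$ and $B=CQ^b$ for a constant $C\ge1$. It therefore has $O(Q^{2km^2})$ solutions in the relevant range. By induction, each occurs with probability $O(Q^{-3am^2-3bm^2})=O(Q^{-3km^2})$. The proposition follows.
\end{proof}

\section{Exponential sums}

We now prove Theorem~\ref{hua}. Our first lemma is the differencing argument of Weyl, Davenport and Birch (see \cite[\S2]{B2}), with the shifts confined to prescribed sublattices. It plays the role of the fact that, over a finite field, the bias of a multilinear form does not decrease on restriction to subspaces \cite{L}.

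For a form $g$ of degree $k$, write $\Delta_ug(x)=g(x+u)-g(x)$. The \emph{polarization} of $g$ is the multilinear map $(u_1,\ldots,u_k)\mapsto\Delta_{u_1}\cdots\Delta_{u_k}g$.

\begin{lem}\label{weyl}
Let $k\ge2$, and let $\iota_1,\ldots,\iota_k\colon\Z^l\to\Z^h$ be linear maps. Fix $c>0$, sufficiently small in terms of these maps, and put $Q=\lfloor cP\rfloor$. Let $\xi_1,\ldots,\xi_k\in\Z^l$ be random vectors whose coordinates are independent copies of $\xi$. Then, uniformly over all real forms $g$ of degree $k$ on $\Z^h$,
\[
\Bigl|P^{-h}\sum_{|x|\le P}e(g(x))\Bigr|^{2^{k-1}}
\ll(\log P)^h\,\E\,e\bigl(\Phi(\iota_1\xi_1,\ldots,\iota_k\xi_k)\bigr),
\]
where $\Phi$ is the polarization of $g$.
\end{lem}

\begin{proof}
Put $Q_0=\lfloor Q/4\rfloor$, and let $U$ and $U'$ be the sets of $u\in\Z^l$ with $|u|\le Q_0$ and $|u|\le2Q_0$ respectively. Let $\phi$ be a function supported on $|x|\le P$. We have $\sum_x\phi(x)=\sum_x\E_v\,\phi(x+\iota_jv)$, where $v$ is uniform on $\{0,\ldots,Q_0\}^l$, and only $O(P^h)$ values of $x$ contribute. The Cauchy--Schwarz inequality yields
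\[
\Bigl|P^{-h}\sum_x\phi(x)\Bigr|^2
\ll\E_{u\in U}\Bigl|P^{-h}\sum_x\phi(x+\iota_ju)\overline{\phi(x)}\Bigr|.
\]
Apply this for $j=1,\ldots,k-1$ in turn, using Cauchy--Schwarz between the steps. The final inner sum runs over a box of side $O(P)$. Its phase is affine in $x$, with coefficients
\[
\lambda_i=\Phi(\iota_1u_1,\ldots,\iota_{k-1}u_{k-1},\mathbf e_i),\qquad 1\le i\le h,
\]
where the $\mathbf e_i$ are the standard basis vectors. Thus the left hand side of the lemma is
\begin{equation}\label{mins}
\ll\E_{u_1,\ldots,u_{k-1}\in U}\prod_{i=1}^h\min\Bigl(1,\frac1{P\|\lambda_i\|}\Bigr).
\end{equation}

Fix $u_1,\ldots,u_{k-2}$, and divide $(\R/\Z)^h$ into cubes of side $1/P$. The vector $(\lambda_i)$ is linear in $u_{k-1}$. By taking differences, the number of $u_{k-1}\in U$ for which it lies in a given cube is at most the number of $u_{k-1}\in U'$ satisfying
\begin{equation}\label{small}
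\|\lambda_i\|\le1/P\qquad(1\le i\le h).
\end{equation}
The suprema of the product in \eqref{mins} over the cubes have sum $O((\log P)^h)$. By \eqref{fejer}, the expression \eqref{mins} is therefore $O((\log P)^h)$ times the probability that \eqref{small} holds with $u_j=\xi_j$ for $j<k$.

Given $\xi_1,\ldots,\xi_{k-1}$, the average of $e(\Phi(\iota_1\xi_1,\ldots,\iota_k\xi_k))$ over $\xi_k$ is a product of $l$ values of $\varphi$, taken at fixed integer combinations of the $\lambda_i$. It is always non-negative. If \eqref{small} holds and $c$ is small enough, it is at least $2^{-l}$ by \eqref{fejer}. This proves the lemma.
\end{proof}

Let $f$ be as in Theorem~\ref{hua}, let $V=V_n(f)$ and $L=V\cap M_n(\Z)$, and let $\Phi_f$ be the polarization of $f\colon M_n(\Z)^d\to L$. By a \emph{product system of size $m$} we mean linear maps
\[
\iota_1,\ldots,\iota_k\colon M_m(\Z)\to M_n(\Z)^d,\qquad \psi\colon M_m(\Z)\to L
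\]
such that, identically,
\[
\Phi_f(\iota_1H_1,\ldots,\iota_kH_k)=\psi(H_1\cdots H_k).
\]
Its \emph{range} is the $\Q$-span of the image of $\psi$. We construct product systems by a block version of the staircase substitution of Amitsur and Levitzki \cite{AL}.

\begin{lem}\label{systems}
The space $V$ is the sum of the ranges of at most $7k^2$ product systems.
\end{lem}

\begin{proof}
Each $\bX\in M_n(\Z)^d$ gives a system of size $1$, with $\iota_j(h)=h\bX$ and $\psi(z)=k!\,zf(\bX)$. If $n\le k$, then $\dim V\le k^2$ and these systems suffice.

Suppose that $n>k$, and put $m=\lfloor n/(k+1)\rfloor$. Then
\[
3m\le n\le(2k+1)m.
\]
Choose disjoint $m$-element subsets $I_0,\ldots,I_k$ of $\{1,\ldots,n\}$, and a monomial $x_{i_1}\cdots x_{i_k}$ which occurs in $f$ with coefficient $c\ne0$. Let $\iota_jH$ be the tuple whose $i_j$th matrix has $H$ in the block $I_{j-1}\times I_j$, all other entries of the tuple being zero.

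The polarization is obtained by substituting the $k$ arguments into the $k$ positions of each monomial in all possible orders. A product of our blocks vanishes unless they occur in the order $1,\ldots,k$, and in that order only the chosen monomial contributes. Hence $\Phi_f(\iota_1H_1,\ldots,\iota_kH_k)$ has $cH_1\cdots H_k$ in the block $I_0\times I_k$ and zeros elsewhere. This is a product system whose range is the space of matrices supported on that block.

We may conjugate this system by any element of $\GL_n(\Q)$ and then clear denominators in the $\iota_j$. Now let $A\subseteq B$ be subspaces of $\Q^n$ with $\dim A\le m$ and $\operatorname{codim}B\le m$. We can enlarge $A$ and shrink $B$ until both inequalities are equalities, preserving the inclusion. It follows that the space
\[
\mathcal U(A,B)=\{Z\in M_n(\Q):\operatorname{im}Z\subseteq A,\ \ker Z\supseteq B\}
\]
lies in the range of a single product system.

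Write $\Q^n=E_1\oplus\cdots\oplus E_r$, where $r\le2k+1$, all $\dim E_i\le m$, and $\dim E_1=\dim E_2=m$. Let $p_i$ be the projection onto $E_i$. The $r(r-1)$ off-diagonal blocks $\Hom(E_j,E_i)$ have the form $\mathcal U(A,B)$. If $j\ge2$ and $\gamma\colon E_j\to E_1$ has a left inverse $\gamma'$, then
\[
\{(1+\gamma)Z(p_j-\gamma'p_1):Z\in\End(E_j)\}
\]
also has this form, because $(p_j-\gamma'p_1)(1+\gamma)=0$ on $E_j$. Modulo off-diagonal blocks, its elements are the matrices $Z-\gamma Z\gamma'$.

Take one such space for each $j\ge2$. Modulo the spaces chosen so far, every matrix of trace zero is congruent to an element of $\fsl(E_1)$. For $j=2$, take also the spaces attached to $g_1\gamma$ and $g_2\gamma$, where $g_1,g_2\in\GL(E_1)$ have only scalars in their common centralizer. (A diagonal matrix with distinct entries and a cyclic permutation matrix will do.) Taking differences, we obtain all $Z-g_iZg_i^{-1}$ with $Z\in\End(E_1)$. These span $\fsl(E_1)$, since their orthogonal complement under the trace form is the common centralizer.

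We have spanned $\fsl_n(\Q)$ by $r(r-1)+(r-1)+2=r^2+1$ spaces. In particular $V\supseteq\fsl_n(\Q)$. If $V=M_n(\Q)$, we add one system of size $1$. Finally, $(2k+1)^2+2\le7k^2$ for $k\ge2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{hua}]
Take the $J\le7k^2$ systems of Lemma~\ref{systems}, with sizes $m_\nu$ and maps $\psi_\nu$. Apply Lemma~\ref{weyl} to $g=\theta\cdot f$ for each of them, with the same $Q\asymp P$, and raise the result to the power $t_k=3^{k-1}$. This gives
\[
\bigl|P^{-dn^2}S_f(\theta)\bigr|^{6^{k-1}}\ll P^\e\,\E\,e\bigl(\theta\cdot\psi_\nu(W^{(\nu)})\bigr),
\]
where $W^{(\nu)}$ is the random matrix $W_k$ of size $m_\nu$. We take the $W^{(\nu)}$ independent. Multiplying these inequalities and integrating, we find that
\[
\int\bigl|P^{-dn^2}S_f(\theta)\bigr|^{J6^{k-1}}d\theta
\ll P^{J\e}\,\Pr\Bigl[\sum_\nu\psi_\nu(W^{(\nu)})=0\Bigr].
\]

Let $h=\sum_\nu m_\nu^2$. The linear map $\sum_\nu\psi_\nu\colon\Z^h\to L$ has rank $R$, so its kernel contains $O(P^{k(h-R)})$ points of size $O(P^k)$. By Proposition~\ref{products}, the tuple $(W^{(\nu)})$ equals any one of them with probability $O(P^{-kh})$. The probability above is therefore $O(P^{-kR})$. Since $J6^{k-1}\le s(k)$ and $S_f(\theta)\ll P^{dn^2}$, the theorem follows.
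\end{proof}

\section{The asymptotic Waring problem}

With Theorem~\ref{hua} in hand, any power saving on the minor arcs is enough, and it does not matter if the saving deteriorates as $n$ grows. Estimates in one variable will therefore suffice.

Let $f$ be as in Theorem~\ref{hua}, and put $h=dn^2$. The coefficients of the polynomial map $f\colon\Z^h\to M_n(\Z)$ lie in $L=\Z^R$. For $\alpha\in(\Q/\Z)^R$ of order $q$, and for $\beta\in\R^R$, define
\[
G_f(\alpha)=q^{-h}\sum_{\bX\bmod q}e(\alpha\cdot f(\bX)),\qquad
I_f(\beta)=\int_{[-1,1]^h}e(\beta\cdot f(\bX))\,d\bX.
\]
The Chinese remainder theorem shows that $G_f(\alpha)$ is the product of the values of $G_f$ at the primary components of $\alpha$. Splitting into residue classes and comparing sums with integrals gives the usual approximation (cf.\ \cite[\S5]{B2}): for $q\le P$,
\begin{equation}\label{approx}
P^{-h}S_f(\alpha+P^{-k}\beta)=G_f(\alpha)I_f(\beta)+O\bigl(q(1+|\beta|)/P\bigr).
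\end{equation}

Let $\mathfrak M(T)$ be the union of the boxes $\{\alpha+P^{-k}\beta:|\beta|\le T\}$ over all $\alpha$ with $\ord\alpha\le T$. There are at most $T^{R+1}$ such boxes, and they are disjoint if $2T^3<P^k$.

\begin{lem}\label{pointwise}
The following estimates hold.
\begin{enumerate}[\rm(i)]
\item $G_f(\alpha)\ll(\ord\alpha)^{\e-2^{1-k}}$.
\item $I_f(\beta)\ll(1+|\beta|)^{-1/k}$.
\item For each $0<\eta<1$ there is $\delta>0$ such that $S_f(\theta)\ll P^{h-\delta}$ for all $\theta\notin\mathfrak M(P^\eta)$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose $\mathbf Y_1,\ldots,\mathbf Y_R\in\Z^h$ such that the vectors $v_j=f(\mathbf Y_j)$ generate a subgroup of finite index $\kappa$ in $L$. For any $\bX$, the coefficient of $t^k$ in $\theta\cdot f(\bX+t\mathbf Y_j)$ is $\theta\cdot v_j$.

We recall Weyl's inequality \cite[Lemma 2.4]{V}. If the coefficient of $t^k$ in a real polynomial $g$ of degree at most $k$ is within $b^{-2}$ of a reduced fraction with denominator $b$, then the sum of $e(g(t))$ over an interval of length $O(H)$ is
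\[
\ll H^{1+\e}\bigl(b^{-1}+H^{-1}+bH^{-k}\bigr)^{2^{1-k}}.
\]

(i) Suppose first that $q=\ord\alpha$ is a prime power. Then some $\alpha\cdot v_j$ has denominator between $q/\kappa$ and $q$. Write $G_f(\alpha)$ as the average over $\bX$ of $q^{-1}\sum_{t=1}^qe(\alpha\cdot f(\bX+t\mathbf Y_j))$, and apply Weyl's inequality with $H=q$. The general case follows by multiplicativity, since a constant factor for each prime divisor of $q$ contributes $O(q^\e)$.

(ii) Some $j$ satisfies $|\beta\cdot v_j|\gg|\beta|$. Integrate first along the lines parallel to $\mathbf Y_j$. By van der Corput's lemma \cite[Chapter VIII, \S1]{St}, the integral of $e(g(t))$ over an interval on which $|g^{(k)}|\ge\lambda$ is $O(\lambda^{-1/k})$. This gives the bound.

(iii) Put $\eta'=\eta/(R+1)$, and lift $\theta$ to $\R^R$. By Dirichlet's theorem there are reduced fractions $a_j/b_j$ with
\[
b_j\le P^{k-\eta'},\qquad |\theta\cdot v_j-a_j/b_j|\le b_j^{-1}P^{\eta'-k}.
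\]
Suppose that all $b_j\le P^{\eta'}$. The solution $\alpha$ of the equations $\alpha\cdot v_j=a_j/b_j$ has order at most $\kappa P^{R\eta'}$ modulo $\Z^R$, and $|\theta-\alpha|\ll P^{\eta'-k}$. For large $P$ this places $\theta$ in $\mathfrak M(P^\eta)$.

Hence some $b_j>P^{\eta'}$. The cube $|\bX|\le P$ meets $O(P^{h-1})$ cosets of $\Z\mathbf Y_j$, each in a progression of length $O(P)$. Weyl's inequality on these progressions gives the claim for any $\delta<2^{1-k}\eta'$.
\end{proof}

The convergence of the singular series and of the singular integral can now be read off from the mean value estimate.

\begin{lem}\label{tails}
If $s>s(k)$, there is $\delta>0$ such that, for all $T\ge2$,
\[
\sum_{\ord\alpha>T}|G_f(\alpha)|^s\ll T^{-\delta},\qquad
\int_{|\beta|>T}|I_f(\beta)|^s\,d\beta\ll T^{-\delta}.
\]
\end{lem}

\begin{proof}
Take $P=\lceil T^{2R+4}\rceil$. Integrating over the disjoint boxes of $\mathfrak M(T)$, and using \eqref{approx} and Theorem~\ref{hua}, we get
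\[
\Bigl(\sum_{\ord\alpha\le T}|G_f(\alpha)|^{s(k)}\Bigr)
\Bigl(\int_{|\beta|\le T}|I_f(\beta)|^{s(k)}d\beta\Bigr)
\ll P^\e+\frac{T^{2R+3}}P.
\]
Each factor on the left is $\gg1$, because $G_f(0)=1$ and $I_f$ is continuous with $I_f(0)>0$. Hence each is $O(T^\e)$ for every $\e>0$. On a dyadic range of $\ord\alpha$ or of $|\beta|$, the remaining $s-s(k)$ factors save a fixed power, by Lemma~\ref{pointwise}(i) and (ii). Summing over these ranges proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{general}]
Put $G=\prod_iG_{f_i}$ and $I=\prod_iI_{f_i}$. Since $\prod_{i=1}^s|z_i|\le\sum_i|z_i|^s$, Lemma~\ref{tails} shows that $G$ is absolutely summable and $I$ is integrable, with tails $O(T^{-\delta})$.

\smallskip
(i) The function $I$ is the Fourier transform of the measure defining $\fJ$. That measure therefore has the continuous density
\[
\fJ(Y)=\int_{\R^R}I(\beta)e(-\beta\cdot Y)\,d\beta.
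\]
Likewise, the image of Haar measure under $F\colon\Z_p^D\to L\otimes\Z_p$ has the continuous density
\[
N\mapsto\sum_{\ord\alpha\text{ a power of }p}G(\alpha)e(-\alpha\cdot N).
\]
By orthogonality of characters, the partial sum over $p^a\alpha=0$ is the quotient in the definition of $\sigma_p(N)$. So this density is $\sigma_p$. It follows that
\begin{equation}\label{euler}
\sum_p\sup_N|\sigma_p(N)-1|<\infty,
\end{equation}
and by multiplicativity that $\fS(N)=\sum_\alpha G(\alpha)e(-\alpha\cdot N)$.

\smallskip
(ii) The number of solutions is
\[
\int_{(\R/\Z)^R}\prod_{i=1}^sS_{f_i}(\theta)\,e(-\theta\cdot N)\,d\theta.
\]
Let $\eta=1/(2R+4)$ and $T=P^\eta$. By Lemma~\ref{pointwise}(iii) and Theorem~\ref{hua}, the complement of $\mathfrak M(T)$ contributes at most
\[
P^D\sum_i\int_{\theta\notin\mathfrak M(T)}\bigl|P^{-d_in^2}S_{f_i}(\theta)\bigr|^sd\theta
\ll P^{D-kR-\delta(s-s(k))+\e}.
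\]
By \eqref{approx}, the contribution of $\mathfrak M(T)$ is $P^{D-kR}$ times
\[
\sum_{\ord\alpha\le T}G(\alpha)e(-\alpha\cdot N)
\int_{|\beta|\le T}I(\beta)e(-\beta\cdot N/P^k)\,d\beta
+O\bigl(T^{2R+3}/P\bigr).
\]
The error here is $O(P^{-\eta})$. Completing the sum and the integral introduces a further error $O(T^{-\delta})$, uniformly in $N$. This proves (ii).

\smallskip
(iii) Near a non-singular solution, the implicit function theorem shows that the image measure dominates a positive multiple of Haar measure on a neighborhood of the target. The continuous density $\sigma_p$ or $\fJ$ is therefore positive at the target. The assertion about $\fS$ now follows from \eqref{euler}.
\end{proof}

\section{Some applications}

It remains to verify the local conditions in Theorems~\ref{main} and~\ref{comm}. Part (i) of the next lemma is known (see \cite{M}), and solubility in sums of boundedly many powers is contained in \cite{Ri,Vas}. We include a short proof which gives explicit numbers of summands. Let $E_{ij}$ be the matrix units, and put $U=\sum_{i<n}E_{i,i+1}$.

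\begin{lem}\label{local}
Let $\mathcal O$ be a commutative ring.
\begin{enumerate}[\rm(i)]
\item Every matrix of trace zero in $M_n(\mathcal O)$ has the form $[U,Y]+[U^{\mathsf T},Y']$, where $[A,B]=AB-BA$.
\item If $n\ge2$, every matrix of trace $8\lceil n/2\rceil$ in $M_n(\mathcal O)$ is a sum of eight idempotents.
\end{enumerate}
\end{lem}

\begin{proof}
(i) For $i<n$ we have $[U,E_{i+1,j}]=E_{ij}-E_{i+1,j+1}$, where the last term is omitted if $j=n$. Hence the image of $[U,\cdot]$ contains every upper triangular matrix of trace zero. Transposition deals with the strictly lower triangular matrices.

(ii) Put $a=\lceil n/2\rceil$ and $b=n-a$, so that $b\le a\le2b$. For matrices $B$ and $C$ of sizes $a\times b$ and $b\times a$, the matrix
\[
\varepsilon(B,C)=\begin{pmatrix}1\\ C\end{pmatrix}\begin{pmatrix}1-BC&B\end{pmatrix}
=\begin{pmatrix}1-BC&B\\ C-CBC&CB\end{pmatrix}
\]
is idempotent. Two idempotents $\varepsilon(B,0)$ and $\varepsilon(0,C)$ allow us to adjust the off-diagonal blocks freely. So it suffices to write any pair $(M_1,M_2)\in M_a(\mathcal O)\times M_b(\mathcal O)$ of total trace zero as a sum of six pairs $(-BC,CB)$.

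Splitting the columns of $M_1$ into two groups of at most $b$, we can subtract two such pairs so as to make $M_1=0$. Then $M_2$ has trace zero, and by (i) it is a sum of two commutators. Let $J$ be the $a\times b$ matrix of the coordinate inclusion. The pairs given by $(B,C)=(JZ,YJ^{\mathsf T})$ and $(B,C)=(J,-ZYJ^{\mathsf T})$ have sum $(0,[Y,Z])$. Four further pairs therefore suffice.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Idempotents are $k$th powers, and the integer idempotents span $M_n(\Q)$. So $V_n(x^k)=M_n(\Q)$, and the asymptotic formula is a case of Theorem~\ref{general}.

Let $n\ge2$. Every element of $\Z_p$ is a sum of $4k$ $k$th powers (see \cite[\S2.6]{V}). Hence we can give a matrix in $M_n(\Z_p)$ any prescribed trace by subtracting $4k$ matrices $(xE_{11})^k$. By Lemma~\ref{local}(ii), every matrix in $M_n(\Z_p)$ is thus a sum of $4k+8\le s-1$ $k$th powers.

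Apply this to $N-1$, and take $X_s=1$. The differential of $X^k$ at $1$ is multiplication by $k$, so the resulting solution is non-singular. As in the proof of Theorem~\ref{general}(iii), the continuous function $\sigma_p$ is positive on the compact set $M_n(\Z_p)$, and so has a positive minimum. Together with \eqref{euler}, this bounds $\fS$ below by a positive constant.

Since $M_2(\R)$ contains a copy of $\mathbb C$, every real number is the trace of a $k$th power in $M_n(\R)$. By Lemma~\ref{local}(ii), the matrix $-1$ is a sum of nine real $k$th powers. Taking $X_s=1$ and rescaling, we obtain a non-singular solution of $\sum_iX_i^k=0$ in the open unit cube. Thus $\fJ(0)>0$, and the lower bound for $\fJ$ follows by continuity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{comm}]
Here $k=2$ and $s(2)=168$, and $V=\fsl_n(\Q)$ by Lemma~\ref{local}(i). The same lemma gives, for every $N\in M_n(\Z_p)$ of trace zero, a solution with $A_1=U$ and $A_2=U^{\mathsf T}$. It also shows that the differential at this solution, with respect to $B_1$ and $B_2$, is onto $\fsl_n(\Q_p)$. Hence $\fS\gg1$, as above.

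Over $\R$, taking $A_1=U/2$, $A_2=U^{\mathsf T}/2$ and all other matrices zero gives a non-singular solution with $N=0$. So $\fJ\gg1$ near $0$, and the result follows from Theorem~\ref{general}.
\end{proof}

\end{document}
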